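\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\cE{{\mathcal E}}
\newcommand\cP{{\mathcal P}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\cF{{\mathcal F}}

\title[Self-avoiding walks on nonamenable graphs]{Self-avoiding walks have positive speed on all nonamenable quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

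\begin{document}

\begin{abstract}
We prove that on every nonamenable quasi-transitive graph, the endpoints of a uniform $n$-step self-avoiding walk are at distance of order $n$, outside an event of exponentially small probability. This answers the nonamenable case of a question of Duminil-Copin and Hammond. We also show that the critical two-point function decays exponentially, and that the number of $n$-step self-avoiding walks is $A_n\mu^n$ up to an exponentially small relative error. Here $\mu$ is the connective constant and $A_n$ is positive and periodic in $n$.

These results follow from a characterization of nonamenability: the operator counting $n$-step self-avoiding walks between pairs of vertices has $\ell^2$ norm exponentially smaller than $\mu^n$ exactly when the graph is nonamenable. Applications include all locally finite Cayley graphs of nonamenable groups, and all quasi-transitive graphs with infinitely many ends.
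\end{abstract}

\maketitle

\section{Introduction}

A self-avoiding walk (SAW) is a walk on a graph in which no vertex is repeated. The two basic questions about this polymer model are how many SAWs of a given length there are, and how far a typical one travels; see \cite{MS}. On $\ZZ^d$ the walk is sub-ballistic for $d\geq2$ \cite{DH}, and diffusive for $d\geq5$ \cite{HS}. On graphs with uniform expansion it has long been expected to move at positive speed. The purpose of this paper is to prove that it does.

Throughout, $G=(V,E)$ is an infinite, connected, locally finite, simple graph, with graph distance $d(\cdot,\cdot)$ and automorphism group $\Gamma$. We assume that $G$ is \textbf{quasi-transitive}, meaning that $\Gamma$ has finitely many orbits on $V$. We fix a set $W$ containing one vertex of each orbit. For $A\subset V$, let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$. The graph is \textbf{nonamenable} if
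\[
\iota:=\inf\{|\partial A|/|A|:\ 0<|A|<\infty\}>0.
\]

Let $Z_n(x,y)$ be the number of $n$-step SAWs from $x$ to $y$, and put $c_n(x)=\sum_yZ_n(x,y)$ and $c_n=\max_xc_n(x)$. Hammersley \cite{Ham} proved that the \textbf{connective constant}
\[
\mu=\lim_{n\to\infty}c_n(x)^{1/n}
\]
exists and does not depend on $x$. Since $c_{n+m}\leq c_nc_m$, we have $c_n\geq\mu^n$. Let $\PP_n^x$ be the uniform measure on $n$-step SAWs $\omega$ from $x$. We say that SAWs have \textbf{positive speed} if there are $C,\alpha,\beta>0$ such that
\begin{equation}\label{speed}
\PP_n^x\bigl(d(\omega(0),\omega(n))\leq\alpha n\bigr)\leq Ce^{-\beta n}\qquad(x\in V,\ n\geq1).
\end{equation}
In that case the mean square displacement is of order $n^{2\nu}$ with $\nu=1$. Duminil-Copin and Hammond \cite[Question 5]{DH} asked whether SAWs are ballistic on nonamenable graphs. Hutchcroft \cite{Hut} conjectured that every nonamenable transitive graph satisfies \eqref{speed}, has $c_n\leq C\mu^n$, and has an exponentially decaying critical two-point function.

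Li \cite{Li} proved \eqref{speed} for quasi-transitive graphs with more than one end, under assumptions on a finite cut set and on the components of its complement. A consequence in \cite{Li} is that each finitely generated group with more than one end has some Cayley graph on which SAWs have positive speed. Lehner, Lindorfer and Panagiotis \cite{LLP} removed these assumptions when $G$ has infinitely many ends and $\Gamma$ fixes none of them, and found the asymptotics of $c_n(x)$ in that case. Hutchcroft \cite{Hut} proved his conjecture when $\Gamma$ has a transitive nonunimodular subgroup. Together, \cite{LLP} and \cite{Hut} cover all transitive graphs with infinitely many ends.

Less is known for other one-ended graphs. Nachmias and Peres \cite{NP} treated transitive graphs of degree $\Delta$ and spectral radius $\rho$ with $(\Delta-1)\rho<\mu$. The regular tessellations of the hyperbolic plane were treated by Madras and Wu \cite{MW} and Panagiotis \cite{Pan}. It is also shown in \cite{Pan} that \eqref{speed} holds whenever polygons are exponentially rarer than SAWs. Grimmett \cite{Gri} records this property as believed to hold on all nonamenable transitive graphs.

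Our main theorem settles these conjectures. Write $z=1/\mu$, and define the \textbf{two-point function} by $\cG_y=\sum_{n\geq0}y^nZ_n$.

\begin{theorem}\label{main}
Let $G$ be a nonamenable quasi-transitive graph.
\begin{enumerate}
\item[A.] SAWs on $G$ have positive speed.
\item[B.] There are $C,\kappa>0$ such that $\cG_z(x,x')\leq Ce^{-\kappa d(x,x')}$ for all $x,x'$, and such that at most $Ce^{-\kappa n}\mu^n$ polygons of length $n$ pass through any vertex. The critical bubble diagram $\sum_{x'}\cG_z(x,x')^2$ is finite.
\item[C.] There are $\beta>0$, an integer $p\geq1$, and numbers $A_0(x),\dots,A_{p-1}(x)>0$ such that
\[
c_n(x)=\bigl(A_{n\bmod p}(x)+O(e^{-\beta n})\bigr)\mu^n\qquad(x\in V).
\]
\end{enumerate}
\end{theorem}

The period in Part C cannot be dispensed with, as the biregular tree of degrees $3$ and $4$ shows. We deduce Theorem \ref{main} from the following estimate, where $\|\cdot\|$ is the operator norm on $\ell^2(V)$.

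\begin{theorem}\label{gap}
A quasi-transitive graph is nonamenable if and only if there are $C,\kappa>0$ such that
\begin{equation}\label{eq:gap}
\|Z_n\|\leq Ce^{-\kappa n}\mu^n\qquad(n\geq0).
\end{equation}
\end{theorem}

The main work is the proof of \eqref{eq:gap} for unimodular graphs. We consider random SAWs, called connectors, whose endpoint kernel has norm $e^{-s}$ and whose probabilities exceed the critical weights $z^{|\omega|}$ by a factor of at most $e^{\theta s}$. Loop-erased random walk provides connectors with some finite cost $\theta$, and a negative cost is impossible by the definition of $\mu$. If \eqref{eq:gap} fails, there is a large supply of walks that contain almost no connectors. Alternating such walks with connectors produces longer connectors. Their joints can be recognized, so little weight is lost to overcounting, and the cost drops by $1/6$. Finitely many repetitions give a contradiction.

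The insertion of recognizable patterns goes back to Kesten \cite{Kes}, and is also the basis of \cite{Li}. The use of $\ell^2$ operator bounds follows Hutchcroft's work on percolation \cite{Hut2}. The percolation counterpart of \eqref{eq:gap} was recently proved in \cite{OAI}. That proof is close in spirit to ours: it also improves a ratio between the price of a construction and the smallness of its endpoint kernel, and it also plays row sums against operator norms. It relies on tools specific to percolation, and none of its results is used here. For nonunimodular graphs we extend the argument of \cite{Hut} to the quasi-transitive case.

\begin{corollary}\label{ends}
Theorem \ref{main} applies to every quasi-transitive graph with more than two ends, and to every locally finite Cayley graph of a finitely generated nonamenable group.
\end{corollary}

\begin{example}
SAWs have positive speed on the Cayley graphs of $\mathrm{SL}_3(\ZZ)$ and of every non-elementary hyperbolic group, for every finite generating set. The same holds on $H\times\ZZ^d$ for every nonamenable quasi-transitive graph $H$.
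\end{example}

Two-ended graphs are amenable and are not treated here; for these, see Alm and Janson \cite{AJ} and \cite{Li}. The question in \cite{DH} also asks about amenable graphs on which simple random walk is ballistic. We do not resolve that part, and Theorem \ref{gap} shows that the estimate \eqref{eq:gap} is false there.

Theorem \ref{gap} is proved in Section \ref{uni} for unimodular graphs and in Section \ref{nonuni} for nonunimodular graphs. Section \ref{AB} contains the proof of Theorem \ref{main} A and B, and Section \ref{C} that of Theorem \ref{main} C. Corollary \ref{ends} is proved in Section \ref{sec:ends}.

\section{Proof of Theorem \ref{gap} when $G$ is unimodular}\label{uni}

We begin with conventions and facts that are used throughout the paper.

\subsection{Kernels and mass transport}
A walk $\omega$ has length $|\omega|$, initial vertex $\omega^-$, terminal vertex $\omega^+$ and subwalks $\omega[i,j]$. When discussing intersections we identify a walk with its set of vertices. The letters $c,C$ denote positive constants that may change from line to line. Since $z\leq1$ and $c_n^{1/n}\to\mu$,
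\begin{equation}\label{subexp}
S(L):=\sum_{j\leq L}c_jz^j=e^{o(L)}\qquad(L\to\infty).
\end{equation}

A \emph{kernel} is a nonnegative function on $V\times V$, and \emph{invariant} always means invariant under $\Gamma$. The norm of a kernel is monotone in its entries and is at least each entry. By the Schur test, its square is at most the largest row sum times the largest column sum. In particular $\|Z_n\|\leq c_n$. The kernel $B_r(x,y)=\mathbf 1\{d(x,y)\leq r\}$ has norm at most $b_r$, the largest volume of a ball of radius $r$.

A nonnegative function $F$ on walks has the kernel $F(x,y)=\sum_{\omega^-=x,\,\omega^+=y}F(\omega)$, whose norm we write as $\|F\|$. The kernel of a set $\mathcal A$ of walks is that of $z^{|\omega|}\mathbf 1_{\mathcal A}(\omega)$, and its norm is $\|\mathcal A\|$. We write $\mathcal A_{\leq j}$ for the members of $\mathcal A$ of length at most $j$.

Suppose that $G$ is amenable. For finite $A$, all but $b_n|\partial A|$ vertices of $A$ are at distance more than $n$ from its complement. Testing $Z_n$ on $\mathbf 1_A$ with $|\partial A|/|A|\to0$ gives $\|Z_n\|\geq\min_xc_n(x)$, so \eqref{eq:gap} fails. \emph{From now until the end of Section \ref{C}, $G$ is nonamenable.} As $Z_{n+m}\leq Z_nZ_m$ entrywise, \eqref{eq:gap} will follow once we show that
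\begin{equation}\label{one}
\|Z_n\|<\mu^n\quad\text{for some }n\geq1.
\end{equation}

Let $h(x)$ be the logarithm of the left Haar measure of the stabilizer of $x$ in $\Gamma$. The difference $h(x)-h(y)$ is an invariant function of $(x,y)$. The \emph{mass-transport principle} \cite[Section 8.2]{LP} states that, for every invariant kernel $F$ and all $u,v\in V$,
\begin{equation}\label{mtp}
\sum_{y\in\Gamma v}F(u,y)=\sum_{x\in\Gamma u}F(x,v)\,e^{h(x)-h(v)}.
\end{equation}
The graph is \emph{unimodular} if $h$ is constant on each orbit. We assume this for the rest of the section, and fix one orbit $O$. By \eqref{mtp}, an invariant kernel on $O\times O$ has equal row and column sums. Also, since $h$ is bounded, every invariant kernel satisfies
\begin{equation}\label{rows}
\|F\|\leq C\max_x\sum_yF(x,y).
\end{equation}

\subsection{Connectors}

\begin{definition}\label{def}
Let $(Q_k)_{k\geq1}$ be invariant nonnegative functions on the SAWs with both endpoints in $O$, such that $\sum_{f^-=x}Q_k(f)=1$ for all $x\in O$. We call $(Q_k)$ a \emph{connector system of cost} $\theta\in\mathbb R$ if there are $s>0$, an integer $K\geq1$, and an invariant kernel $g$ with $\|g\|<\infty$, such that for all $k$:
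\begin{enumerate}
\item $|f|\leq Kk$ whenever $Q_k(f)>0$;
\item $\|Q_k\|\leq Ke^{-sk}$;
\item $Q_k(f)\leq Ke^{\theta sk}z^{|f|}$ for all $f$;
\item for all $x\in O$ and $u\in V$,
\[
\sum_{f^-=x,\ f\ni u}Q_k(f)\leq g(x,u),\qquad\sum_{f^+=x,\ f\ni u}Q_k(f)\leq g(x,u).
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{base}
There is a connector system of some cost $\theta\geq0$. There is none of negative cost.
\end{lemma}

\begin{proof}
Choose $r_0$ so that every vertex is within distance $r_0$ of every orbit, and put $L=2r_0+1$. Join distinct vertices of $O$ when their distance is at most $L$. This gives a connected transitive graph which is quasi-isometric to $G$, and hence nonamenable. The transition kernel $P$ of its simple random walk is therefore symmetric with $\|P\|=e^{-s}<1$; see \cite[Chapter 6]{LP}.

Run this walk for $k$ steps, replace each step by a uniformly chosen geodesic of $G$, and erase loops chronologically. Let $Q_k$ be the law of the result. Its length is at most $Lk$ and its kernel is $P^k$, giving (1) and (2). Since $Q_k(f)\leq1\leq\mu^{Lk}z^{|f|}$ on the support of $Q_k$, (3) holds with $\theta=s^{-1}L\log\mu$. Both parts of (4) hold with $g=\sum_{j\geq0}P^jB_L$.

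For any system, (1) and (3) give $1\leq Ke^{\theta sk}S(Kk)$. By \eqref{subexp}, this forces $\theta\geq0$.
\end{proof}

\begin{proposition}\label{step}
Suppose that $\|Z_n\|\geq\mu^n$ for all $n$. If there is a connector system of cost $\theta\geq0$, then there is one of cost $\theta-\frac16$.
\end{proposition}

If \eqref{one} were false, repeated use of Proposition \ref{step} would produce a system of negative cost, contrary to Lemma \ref{base}. So it remains to prove the proposition. We assume its hypothesis, and fix a system $(Q_k)$ of cost $\theta\geq0$ together with $s,K,g$. In the rest of this section, the constants $c,C$ may depend on this system and on $G$, but on nothing else.

\subsection{Exposed vertices}
Put $\epsilon=1/20$. For a finite set $A\subset V$, call $y\in O$ \emph{free for $A$} if $\sum_{u\in A}g(y,u)\leq\epsilon$. As $g(y,y)\geq1$, a free vertex lies outside $A$. Given an integer $t$, a \emph{route for $A$} from $u\in A$ is a SAW of length at most $t$ which starts at $u$, meets $A$ nowhere else, and ends at a free vertex. We say that $u$ is \emph{exposed in $A$} if it has a route. A vertex exposed in $A$ is exposed in every subset of $A$ that contains it.

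\begin{lemma}\label{exposed}
There are $t\geq1$ and $\varrho>0$ such that every finite set $A$ has at least $\varrho|A|$ exposed vertices.
\end{lemma}

\begin{proof}
At most $\epsilon^{-2}\|g\|^2|A|$ vertices of $O$ are not free. For $t\geq r_0$, nonamenability shows that at least $(1+\iota)^{t-r_0}|A|/b_{r_0}$ vertices of $O$ are within distance $t$ of $A$. So we can choose $t$, independently of $A$, such that at least $|A|$ of them are free. A shortest path from $A$ to such a vertex is a route. Each vertex of $A$ starts routes to at most $b_t$ vertices, so $\varrho=1/b_t$ works.
\end{proof}

Fix this $t$, and put $\tilde g=g+B_t$. Choose $R>4t$ such that
\begin{equation}\label{R}
\sum_u\tilde g(y,u)\tilde g(y',u)\leq\epsilon\qquad\text{for all }y,y'\in O\text{ with }d(y,y')\geq R-2t.
\end{equation}
This is possible by the Cauchy--Schwarz inequality. Indeed, the rows of $\tilde g$ indexed by $O$ are images of one square-summable function, and each $u$ is at distance at least $d(y,y')/2$ from $y$ or from $y'$.

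Let $\cE$ be the set of SAWs $w$ both of whose endpoints are exposed in $w$. Let $\cE^*$ consist of those $w\in\cE$ with $d(w^-,w^+)>R$, and put $N_j=\|\cE^*_{\leq j}\|$.

\begin{lemma}\label{supply}
\textup{(a)} $\|\cE_{\leq j}\|\leq C+N_j^2$ for all $j$.

\textup{(b)} There is $\delta>0$ such that $N_n\geq\delta n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
(a) If $w\in\cE$ and $\varrho|w|>2b_R$, then $w$ has an exposed vertex at distance more than $R$ from both endpoints. Cutting there gives two members of $\cE^*$. The remaining walks have bounded length.

(b) Suppose that $N_n=o(n)$. For $\lambda>0$, let $E_\lambda$ be the kernel of the function $(ze^{-\lambda})^{|w|}\mathbf 1_{\cE^*}(w)$. Summation by parts gives
\[
\|E_\lambda\|\leq(1-e^{-\lambda})\sum_ne^{-\lambda n}N_n=o(1/\lambda)\qquad(\lambda\downarrow0).
\]
Define $v>0$ by $(1+v)^{\varrho/b_R}=e^{2\lambda}$. Then $v=O(\lambda)$, so we may fix $\lambda$ with $v\|E_\lambda\|<1$. The kernel $\cG:=\cG_{ze^{-\lambda}}$ is bounded, because $\|Z_n\|\leq c_n$.

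Every SAW $\omega$ has a set $I$ of at least $\varrho|\omega|/b_R$ exposed vertices at mutual distances greater than $R$. Hence
\[
(ze^{\lambda})^{|\omega|}\leq(ze^{-\lambda})^{|\omega|}\sum_{I'\subset I}v^{|I'|}.
\]
Cut $\omega$ at the vertices of $I'$. The resulting subwalks determine $(\omega,I')$, and all but the first and the last belong to $\cE^*$. Therefore, entrywise,
\[
\sum_n(ze^\lambda)^nZ_n\leq\cG+\sum_{j\geq1}v^j\,\cG E_\lambda^{j-1}\cG.
\]
The right side is a bounded operator. This contradicts $\|Z_n\|\geq\mu^n$.
\end{proof}

From now on $n$ is a large integer with $N_n\geq\delta n$, and $o(1)$ refers to $n\to\infty$ along such integers. Put
\[
k=\lceil5s^{-1}\log n\rceil,\qquad r=Ke^{-sk},\qquad\ell=Kk+2t.
\]
Thus $\|Q_k\|\leq r$, $cn^{-5}\leq r\leq Cn^{-5}$, and $\ell\leq C\log n$.

\subsection{Junctions and pieces}
Let $\sigma,\tau$ be disjoint SAWs of length at most $t$, and let $f$ be a SAW from $\sigma^+$ to $\tau^-$. Let $j$ be the first time at which $f$ visits $\tau$, and let $i$ be the last time before $j$ at which it visits $\sigma$. Follow $\sigma$ up to $f(i)$, then $f[i,j]$, and then $\tau$ from $f(j)$ onwards. The result is a SAW from $\sigma^-$ to $\tau^+$, which we call the \emph{junction} $\eta(\sigma,f,\tau)$. Define
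\begin{gather*}
J(\eta)=\sum_{(\sigma,f,\tau):\ \eta(\sigma,f,\tau)=\eta}Q_k(f),\qquad
\Lambda=\max\Bigl\{1,\ \max_\eta J(\eta)z^{-|\eta|}\Bigr\},\\
a(\eta)=\frac{J(\eta)}{\Lambda z^{|\eta|}}.
\end{gather*}
Then $0\leq a\leq1$, and $a(\eta)=0$ unless $1\leq|\eta|\leq\ell$.

\begin{lemma}\label{junction}
$\|J\|\leq Cn^{-5}$ and $\Lambda\leq n^{5\theta+o(1)}$.
\end{lemma}

\begin{proof}
The kernel of $J$ is at most $(\sum_{j\leq t}Z_j)Q_k(\sum_{j\leq t}Z_j)$, which gives the first bound.

Given $\eta$, there are boundedly many choices for $\sigma$, $\tau$ and the retained part $f[i,j]$, whose length is at least $|\eta|-2t$. The two discarded parts of $f$ are SAWs of length at most $Kk$ with prescribed initial vertices. By Definition \ref{def}(3),
\[
J(\eta)\leq Ce^{\theta sk}S(Kk)^2z^{|\eta|}.
\]
Now use \eqref{subexp} and $\theta\geq0$.
\end{proof}

The next lemma selects a family of walks of large norm that contain few junctions.

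\begin{lemma}\label{pieces}
For large $n$ there are an integer $n_0\geq1$ and an invariant set $\cP\subset\cE^*_{\leq n}$ with $\|\cP\|\geq cn/\log n$, such that every $w\in\cP$ satisfies $n_0\leq|w|<2n_0$ and
\begin{equation}\label{plain}
\sum_{w=w'\eta w'':\ w',w''\in\cE}a(\eta)\leq1.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_1\leq n$ be the least integer with $N_{n_1}\geq\delta n$. By Lemma \ref{supply}(a), $\|\cE_{\leq n_1-1}\|\leq Cn^2$. If $w\in\cE^*_{\leq n_1}$ violates \eqref{plain}, then
\[
z^{|w|}\leq\sum_{w=w'\eta w'':\ w',w''\in\cE_{\leq n_1-1}}z^{|w'|}J(\eta)z^{|w''|},
\]
because $\Lambda\geq1$. So the set of these walks has norm at most $Cn^4\|J\|\leq C/n$. The other members of $\cE^*_{\leq n_1}$ form a set of norm at least $\delta n/2$. Divide them by length into at most $1+\log_2n$ dyadic classes, and let $\cP$ be a class of largest norm.
\end{proof}

\begin{lemma}\label{parse}
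For every SAW $\omega$ and every $m\geq1$,
\[
\sum\ \prod_{i=1}^{m-1}a(\eta_i)\leq(t+1)^2(1+\ell^2)^{m-1},
\]
where the sum is over decompositions $\omega=\tau w_1\eta_1w_2\cdots\eta_{m-1}w_m\sigma$ with $|\tau|,|\sigma|\leq t$ and all $w_i\in\cP$.
\end{lemma}

\begin{proof}
For a time $p$, consider the pairs $(i,j)$ with $p\leq i<j\leq i+\ell$ such that $\omega[p,i]\in\cP$ and $\omega[j,j']\in\cP$ for some $j'$. We claim that the sum of $a(\omega[i,j])$ over these pairs is at most $1+\ell^2$. The lemma follows by choosing $\tau$ and $\sigma$ and summing over the junctions one at a time.

Let $i^*$ be the largest $i$ that occurs in such a pair. At most $\ell^2$ pairs have $j>i^*$, and each contributes at most $1$. Suppose that $j\leq i^*$, and put $w''=\omega[j,i^*]$. Both $i-p$ and $i^*-p$ lie in $[n_0,2n_0)$, so $|w''|<n_0$. Thus $w''$ is an initial segment of $\omega[j,j']\in\cP$, and its first vertex is exposed in $w''$. It is also a final segment of $\omega[p,i^*]\in\cP$, so its last vertex is exposed in $w''$. Hence $w''\in\cE$. By \eqref{plain}, applied to $w=\omega[p,i^*]$, these pairs contribute at most $1$ in total.
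\end{proof}

\subsection{Construction of cheaper connectors}
A \emph{block} is a triple $(\tau,w,\sigma)$ in which $w\in\cP$, $\sigma$ is a route for $w$ from $w^+$, and $\tau$ is the reversal of a route for $w$ from $w^-$. Since $R>4t$, the concatenation $\tau w\sigma$ is a SAW. Its endpoints lie in $O$, at distance at least $R-2t$ from each other.

Let $M$ be the sum of $z^{|w|}$ over the blocks starting at a given vertex of $O$, and give each block probability $z^{|w|}/M$. The resulting endpoint kernel $H$ is doubly stochastic on $O$, so $\|H\|\leq1$. The kernel of $\cP$ is at most $MB_tHB_t$, and therefore
\begin{equation}\label{M}
M\geq cn/\log n.
\end{equation}

Starting from $x\in O$, sample a sequence $\xi_1,\xi_2,\dots$ in which each term begins where the previous one ends. The odd terms $\xi_{2i-1}=(\tau_i,w_i,\sigma_i)$ are random blocks, and the even terms $\xi_{2i}=f_i$ are connectors with law $Q_k$. We use two properties of this sequence. First, since $O$ is one orbit, an invariant event concerning the terms after $\xi_p$ is independent of $\xi_1,\dots,\xi_p$. Second, by \eqref{mtp}, the probability of an invariant event may be computed by pinning an endpoint of any one term. The later terms are then sampled forwards and the earlier ones independently backwards, with the same weights.

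For $p<q$ define the \emph{conflict} $E_{p,q}$ as follows:
\begin{itemize}
\item $E_{2i-1,2i}$ is the event that $f_i$ meets $\tau_i\cup w_i$;
\item $E_{2i,2i+1}$ is the event that $f_i$ meets $w_{i+1}\cup\sigma_{i+1}$;
\item for $q\geq p+2$, $E_{p,q}$ is the event that $\xi_p$ meets $\xi_q$.
\end{itemize}
Call the interval $[p,q]$ \emph{good} if there is no conflict between two of its indices. Let $\pi(p,q)$ be the probability of this event, with $\pi(p,p-1)=1$. The proof of the next lemma is that of the Lov\'asz local lemma \cite{EL}.

\begin{lemma}\label{lll}
For large $n$ and all $p\leq q$, we have
\[
\pi(p,q)\geq\tfrac12\pi(p,q-1)\qquad\text{and}\qquad\pi(p,q)\geq\tfrac12\pi(p+1,q).
\]
\end{lemma}

\begin{proof}
Condition on a block, with endpoints $y$ and $y'$. The connector leaving $y'$ meets $w$ with probability at most $\epsilon$, by Definition \ref{def}(4) and because $y'$ is free. It meets $\tau$, which lies within distance $t$ of $y$, with probability at most $\epsilon$ by \eqref{R}. The same bounds, with $\sigma$ in place of $\tau$, hold for the connector arriving at $y$. By \eqref{R} again, the two connectors meet each other with probability at most $\epsilon$. Hence $\PP(E_{p,p+1})\leq2\epsilon$ for all $p$, and $\PP(E_{p,p+2})\leq\epsilon$ for even $p$.

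In every other case, the number $j$ of connectors strictly between $\xi_p$ and $\xi_q$ is at least $(q-p)/4$. Pin the terminal vertex $y$ of $\xi_p$. The probability that $\xi_q$ visits $u$ is $(TU)(y,u)$. Here $T$ is the product of the endpoint kernels of the intervening terms, and $U(y',u)$ is the probability that $\xi_q$ visits $u$ when started at $y'$. Every term has at most $Cn$ vertices, so $\|U\|\leq Cn$ by \eqref{rows}. Also $\|T\|\leq r^j$. Summing over $u\in\xi_p$ gives
\[
\PP(E_{p,q})\leq Cn^2r^j\leq(Cn^{-3})^{(q-p)/4}.
\]
Thus $\PP(E_{p,q})\leq\epsilon_{q-p}$ for numbers $\epsilon_i$ that satisfy $\sum_{i\geq1}2^i\epsilon_i\leq8\epsilon+o(1)\leq\frac12$.

We prove the first inequality by induction on $q-p$. If $[p,q-1]$ is good and $[p,q]$ is not, then for some $1\leq i\leq q-p$ the conflict $E_{q-i,q}$ occurs and $[p,q-i-1]$ is good. These two events are independent, so
\[
\pi(p,q-1)-\pi(p,q)\leq\sum_{i=1}^{q-p}\epsilon_i\,\pi(p,q-i-1)\leq\sum_{i\geq1}2^i\epsilon_i\,\pi(p,q-1).
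\]
This is at most $\frac12\pi(p,q-1)$. The second inequality is proved in the same way, using $E_{p,p+i}$ and the interval $[p+i+1,q]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $m\geq1$, and condition on $[1,2m-1]$ being good. By Lemma \ref{lll}, this event has probability at least $4^{-m}$. On it the junctions $\eta_i=\eta(\sigma_i,f_i,\tau_{i+1})$ are defined, and
\[
\omega=\tau_1w_1\eta_1w_2\cdots\eta_{m-1}w_m\sigma_m
\]
is a SAW. Indeed, each block is self-avoiding, and the only further intersections allowed are those of $f_i$ with $\sigma_i$ and $\tau_{i+1}$, which are removed in forming $\eta_i$. Let $Q'_m$ be the conditional law of $\omega$. We check Definition \ref{def} for $(Q'_m)_{m\geq1}$, with $n$ large and fixed, and with
\[
s'=-\log(4r)=(5+o(1))\log n.
\]
The new constant $K'$ and kernel $g'$ may depend on $n$, but not on $m$.

Condition (1) is clear. Condition (2) follows from $\|Q'_m\|\leq4^mr^{m-1}=r^{-1}e^{-s'm}$.

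For (3), group the sequences that produce $\omega$ according to the decomposition of $\omega$ that they induce. Given this decomposition, the sum of $Q_k(f_i)$ over $(\sigma_i,f_i,\tau_{i+1})$ is at most $J(\eta_i)=\Lambda a(\eta_i)z^{|\eta_i|}$. Lemma \ref{parse} therefore gives
\[
Q'_m(\omega)\leq4^mM^{-m}\Lambda^{m-1}z^{|\omega|-2t}(t+1)^2(1+\ell^2)^{m-1}
\leq C\Bigl(\frac{4\Lambda(1+\ell^2)}{M}\Bigr)^mz^{|\omega|}.
\]
By Lemma \ref{junction} and \eqref{M}, for large $n$,
\[
\frac{4\Lambda(1+\ell^2)}{M}\leq n^{5\theta-1+o(1)}\leq e^{(\theta-1/6)s'}.
\]
So (3) holds with cost $\theta-\frac16$.

For (4), let $L$ bound the length of a term, and let $T_1,T_2,\dots$ be the sequence $H,Q_k,H,Q_k,\dots$. Every vertex of $\omega$ lies on some $\xi_j$. By independence and Lemma \ref{lll},
\begin{align*}
\PP\bigl(u\in\xi_j\mid[1,2m-1]\text{ is good}\bigr)
&\leq\PP(u\in\xi_j)\,\frac{\pi(j+1,2m-1)}{\pi(1,2m-1)}\\
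&\leq2^j(T_1\cdots T_{j-1}B_L)(x,u).
\end{align*}
The sum of these kernels over all $j\geq1$ is invariant and does not depend on $m$. Its norm is at most $b_L\sum_j2^jr^{\lfloor(j-1)/2\rfloor}$, which is finite as $r<1/4$. This proves the first part of (4). For the second part, pin the terminal vertex of $\xi_{2m-1}$ and read the sequence backwards. The same argument applies, with the transposes of the $T_i$ and the other inequality of Lemma \ref{lll}. Take $g'$ to be the sum of the two bounds.
\end{proof}

\section{Proof of Theorem \ref{gap} when $G$ is nonunimodular}\label{nonuni}

In this section $h$ is not constant on orbits. As in \cite{Hut}, we bound bridges by concatenation and then use the decomposition of Hammersley and Welsh \cite{HW}. The new difficulty is that, in a quasi-transitive graph, a vertex need not have both a higher and a lower neighbour.

We first make a harmonic correction to $h$, in the spirit of \cite{GL}. Among the functions $\hat h$ for which $\hat h-h$ is constant on orbits, choose one that minimizes the quadratic expression $\sum_{u\in W}\sum_{y\sim u}(\hat h(y)-\hat h(u))^2$. We call $\hat h$ the \emph{height}. It is not constant, its differences are invariant, and its increments along edges take finitely many values.

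Differentiate the expression with respect to the value of $\hat h-h$ on the orbit of $u$. By invariance, the result is a combination of the differences $\hat h(y)-\hat h(u)$ over $y\sim u$, in which all coefficients are nonzero and have the same sign. This combination vanishes. Call a vertex \emph{active} if it has a neighbour of a different height. Then every active vertex has both a higher and a lower neighbour, and these neighbours are active too.

A \emph{bridge} is a SAW $w$ with active endpoints such that $\hat h(w^+)\leq\hat h(u)\leq\hat h(w^-)$ for all $u\in w$. Its \emph{span} is $\hat h(w^-)-\hat h(w^+)$. Let $D_t$ be the kernel of the set of bridges of span $t$. Only countably many spans occur.

\begin{lemma}\label{bridges}
$\sum_{t\geq0}\|D_t\|<\infty$.
\end{lemma}

\begin{proof}
Fix an active vertex $x$. We claim that from each active $v$ there is a SAW $\eta_v$ to a vertex $v'\in\Gamma x$ with three properties: $\hat h(v')<\hat h(v)-1$; all its other vertices have heights strictly between $\hat h(v')$ and $\hat h(v)$; and its length is at most a constant $\ell$ depending only on $G$.

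To see this, take a strictly descending path of $j$ steps from $v$ and a strictly ascending path of $j$ steps from $x$. Move the second path by an automorphism so that the two terminal vertices are within distance $r_0$, where every vertex is within $r_0$ of every orbit. Join them by a geodesic, and erase loops. This has the required properties when $j$ is a sufficiently large constant.

Fix $T\geq0$ and $n$. Let $M$ be the sum of $z^{|w|}$ over bridges from $x$ with span in $[T,T+1)$ and length at most $n$. Starting at $x$, concatenate $m$ such bridges or their images, following each by the walk $\eta_v$ from its terminal vertex $v$. Comparison of heights shows that the result is a SAW. Once the start of a bridge $w$ in this SAW is known, its end is one of the $\ell$ times preceding the first later visit to a height at most $\hat h(w^-)-T-1$. Thus each SAW arises at most $\ell^m$ times, and
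\[
(Mz^\ell/\ell)^m\leq S(m(n+\ell)).
\]
Letting $m\to\infty$ and using \eqref{subexp} gives $M\leq\ell\mu^\ell$, uniformly in $n$, $T$ and $x$.

Put $\beta_t=\sum_{u\in W}\sum_yD_t(u,y)$. We have shown that $\sum_{T\leq t<T+1}\beta_t\leq C$ for all $T$. The row sums of $D_t$ are at most $\beta_t$. Since $\hat h-h$ is bounded, \eqref{mtp} shows that its column sums are at most $Ce^{-t}\beta_t$. Hence $\|D_t\|\leq Ce^{-t/2}\beta_t$, which is summable.
\end{proof}

\begin{lemma}\label{active}
The set of SAWs with both endpoints active has finite norm.
\end{lemma}

\begin{proof}
Edges at inactive vertices do not change the height. So on a walk with active endpoints, the extreme heights are attained at active vertices. Split the walk at an active vertex of maximal height, and read each half starting from that vertex. Cut each half at its last active vertex of minimal height, then cut the remainder at its last active vertex of maximal height, and continue alternately. This gives bridges and reversed bridges in turn, whose spans decrease strictly from the second one onwards. The norm in question is therefore at most
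\[
\Bigl[\Bigl(1+\sum_t\|D_t\|\Bigr)\prod_t(1+\|D_t\|)\Bigr]^2,
\]
which is finite by Lemma \ref{bridges}.
\end{proof}

\begin{lemma}\label{all}
$\|\cG_z\|<\infty$.
\end{lemma}

\begin{proof}
Let $V_j$ be the set of vertices at distance $j$ from the active set. Let $\cS_j$ be the set of SAWs avoiding $V_0\cup\dots\cup V_{j-1}$. Then $\cS_0$ contains all SAWs, and $\cS_j$ is empty for large $j$. It suffices to show that $\|\cS_{j+1}\|<\infty$ implies $\|\cS_j\|<\infty$.

Let $\cF_j$ consist of the walks in $\cS_j$ whose endpoints lie in $V_j$ and are at distance more than $2j$ from each other. Extending such a walk at both ends by geodesics to $V_0$ gives a SAW with active endpoints, and this operation is injective. Hence $\|\cF_j\|<\infty$ by Lemma \ref{active}.

Suppose that $\omega\in\cS_j$ visits $V_j$ more than $b_{4j}$ times, first at $u$ and last at $v$. Then it visits a vertex of $V_j$ at distance more than $4j$ from $u$. So its part from $u$ to $v$ either belongs to $\cF_j$ or splits at that vertex into two members of $\cF_j$. If instead $\omega$ visits $V_j$ at most $b_{4j}$ times, cut it just before and just after each visit. In both cases $\omega$ is a concatenation of a bounded number of single edges and members of $\cS_{j+1}\cup\cF_j$. Thus $\|\cS_j\|<\infty$.
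\end{proof}

Finally, $(n+1)z^nZ_n\leq\sum_{j=0}^nz^nZ_jZ_{n-j}\leq\cG_z^2$ entrywise. By Lemma \ref{all}, \eqref{one} holds for large $n$. This completes the proof of Theorem \ref{gap}. \qed

\section{Proof of Theorem \ref{main} A and B}\label{AB}

In this section we derive the first two parts of Theorem \ref{main} from \eqref{eq:gap}. Note that \eqref{eq:gap} implies $\|\cG_z\|<\infty$. We first need a lemma on the number of SAWs. Its upper bound comes from the classical bubble inequality \cite[Section 1.5]{MS} and a submultiplicativity argument from \cite{Hut}.

\begin{lemma}\label{order}
There is $C$ such that $C^{-1}\leq z^nc_n(x)\leq C$ for all $n$ and $x$.
\end{lemma}

\begin{proof}
Let $x\sim x'$. A SAW from $x'$ either avoids $x$ or visits it, so
\begin{equation}\label{nbr}
c_n(x')\leq c_{n+1}(x)+\sum_{j=0}^nZ_j(x',x)c_{n-j}(x).
\end{equation}
For $z/2\leq y<z$, put $\chi_y(x)=\sum_nc_n(x)y^n$. Then \eqref{nbr} gives $\chi_y(x')\leq C\chi_y(x)$. By quasi-transitivity, the values $\chi_y(v)$, $v\in V$, are comparable to one another, uniformly in $y$.

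Take a SAW from $x$ to $v$ and a second SAW from $v$. Let $u$ be the first vertex of the first walk that lies on the second. Switching walks at $u$ gives a SAW from $x$ with the marked vertex $u$, and leaves two SAWs between $u$ and $v$. Hence
\[
c\,\chi_y(x)^2\leq\sum_v\cG_y(x,v)\chi_y(v)\leq\|\cG_z\|^2\,\frac{d}{dy}\bigl(y\chi_y(x)\bigr).
\]
Integrating gives $\chi_y(x)\leq C/(z-y)$, and so $\sum_jc_jy^j\leq C/(z-y)$. By submultiplicativity and the Cauchy--Schwarz inequality,
\[
(n+1)\sqrt{c_ny^n}\leq\sum_{j=0}^n\sqrt{c_jy^j\,c_{n-j}y^{n-j}}\leq\frac{C}{z-y}.
\]
The choice $y=zn/(n+1)$ proves the upper bound.

Suppose that $\inf_nz^nc_n(x)=0$ for some $x$. Since $c_{n+i}(x)\leq c_n(x)c_i$, the upper bound shows that $z^nc_n(x)\to0$. By \eqref{nbr} and \eqref{eq:gap}, the same holds at each neighbour of $x$, and hence at every vertex. This contradicts $c_n\geq\mu^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} A and B]
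Let $\Delta\geq2$ bound the degrees, so that $b_r\leq\Delta^{r+1}$. By \eqref{eq:gap} and Lemma \ref{order},
\[
\PP_n^x\bigl(d(\omega(0),\omega(n))\leq\alpha n\bigr)\leq\frac{\Delta^{\alpha n+1}\|Z_n\|}{c_n(x)}\leq C\Delta^{\alpha n}e^{-\kappa n}.
\]
Taking $\alpha=\kappa/(2\log\Delta)$ proves Part A.

For Part B, we have $\cG_z(x,x')\leq\sum_{n\geq d(x,x')}z^n\|Z_n\|\leq Ce^{-\kappa d(x,x')}$. The number of polygons of length $n$ through $x$ is at most $\Delta\|Z_{n-1}\|$. The bubble diagram is at most $\|\cG_z\|^2$.
\end{proof}

\section{Proof of Theorem \ref{main} C}\label{C}

We use \eqref{eq:gap} to show that the operator which extends a SAW by one step is quasi-compact. For an invariant complex function $\phi$ on the finite SAWs, define
\[
\cL^n\phi(\omega)=z^n\sum_\xi\phi(\omega\xi),
\]
where the sum is over the $n$-step walks $\xi$ such that $\omega\xi$ is a SAW. These are the powers of $\cL=\cL^1$. Regarding a vertex as a walk of length zero, we have $\cL^n1(x)=z^nc_n(x)$.

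Let $\omega'$ denote $\omega$ with its first step deleted. Put $\nabla\phi(\omega)=\phi(\omega)-\phi(\omega')$ if $|\omega|\geq1$, and $\nabla\phi(\omega)=\phi(\omega)$ if $|\omega|=0$. Thus $\phi(\omega)$ is the sum of $\nabla\phi$ over the final segments of $\omega$. With $\lambda=\kappa/3$, set
\[
\|\phi\|_*=\sup_{\omega,\,n\geq0}e^{\lambda(n-|\omega|)}\cL^n|\nabla\phi|(\omega),\qquad|\phi|_j=\max_{x\in V}\cL^j|\phi|(x).
\]
The functions with $\|\phi\|_*<\infty$ form a Banach space $X$. It contains $1$, and evaluation at any walk is continuous on it.

\begin{lemma}\label{LY}
For all $\phi\in X$ and $m\geq0$, we have $|\phi|_m\leq C\|\phi\|_*$ and
\begin{equation}\label{eq:LY}
\|\cL^m\phi\|_*\leq Ce^{-\lambda m}\|\phi\|_*+C\max_{j\leq m}|\phi|_j.
\end{equation}
\end{lemma}

\begin{proof}
Expanding $\phi$ over final segments and using Lemma \ref{order} gives
\[
|\phi|_m\leq\sum_{j\leq m}z^{m-j}c_{m-j}e^{-\lambda j}\|\phi\|_*\leq C\|\phi\|_*.
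\]
Expanding $\phi(\omega\xi)-\phi(\xi)$ in the same way gives
\begin{equation}\label{past}
\cL^j|\phi|(\omega)\leq|\phi|_j+Ce^{\lambda(|\omega|-j)}\|\phi\|_*.
\end{equation}

Let $|\omega|\geq1$. An extension of $\omega'$ is also an extension of $\omega$ unless it visits $\omega^-$. Cut the exceptional extensions at this visit, say after $i$ steps, and apply \eqref{past} to the remaining $m-i$ steps. We obtain
\begin{align*}
|\nabla\cL^m\phi|(\omega)\leq{}&\cL^m|\nabla\phi|(\omega)\\
&+\sum_{i=0}^mz^iZ_i(\omega^+,\omega^-)\Bigl(|\phi|_{m-i}+Ce^{\lambda(|\omega|+2i-m)}\|\phi\|_*\Bigr).
\end{align*}
This also holds for $|\omega|=0$, thanks to the term $i=0$.

Now apply $\cL^n$ to both sides and evaluate at a SAW $\alpha$. By \eqref{eq:gap},
\[
z^{n+i}(Z_nZ_i)(\alpha^+,\alpha^-)\leq Ce^{-3\lambda(n+i)}.
\]
Therefore
\begin{align*}
\cL^n|\nabla\cL^m\phi|(\alpha)\leq{}&e^{\lambda(|\alpha|-n-m)}\|\phi\|_*+Ce^{-3\lambda n}\max_{j\leq m}|\phi|_j\\
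&+Ce^{\lambda(|\alpha|-2n-m)}\|\phi\|_*.
\end{align*}
Multiplying by $e^{\lambda(n-|\alpha|)}$ proves \eqref{eq:LY}.
\end{proof}

By Lemma \ref{LY}, the powers of $\cL$ are uniformly bounded on $X$. Define $\Pi_m$ by $\nabla\Pi_m\phi(\omega)=\nabla\phi(\omega)\mathbf 1\{|\omega|\leq m\}$. This operator has finite rank, since the walks of length at most $m$ form finitely many orbits. The function $\phi-\Pi_m\phi$ has norm at most $\|\phi\|_*$ and vanishes on those walks. So \eqref{eq:LY} shows that $\cL^m$ is within $Ce^{-\lambda m}$ of the finite-rank operator $\cL^m\Pi_m$.

We now apply the theorem of Yosida and Kakutani \cite{YK}: if an operator $\cL$ has uniformly bounded powers, and one of them is at distance less than $1$ from a compact operator, then $\cL$ has a finite set $\Sigma$ of eigenvalues of modulus $1$, and
\begin{equation}\label{spec}
\cL^n=\sum_{\zeta\in\Sigma}\zeta^nP_\zeta+O(e^{-\beta n})
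\end{equation}
in operator norm, for some $\beta>0$ and projections $P_\zeta$. The next lemma adapts the usual Perron--Frobenius argument.

\begin{lemma}\label{roots}
Every $\zeta\in\Sigma$ is a root of unity.
\end{lemma}

\begin{proof}
Since $\Sigma$ is finite, it suffices to show that $\zeta^q\in\Sigma$ for every $q\geq1$. Let $\cL\phi=\zeta\phi$ with $0\neq\phi\in X$, and put $u_n=\sum_{x\in W}\cL^n|\phi|(x)$. This sequence is bounded by Lemma \ref{LY}, and nondecreasing because $|\phi|\leq\cL|\phi|$. Its limit $u$ is positive, since otherwise \eqref{eq:LY} would force $\phi=0$.

The map $F(w)=w^q/|w|^{q-1}$, with $F(0)=0$, is $q$-Lipschitz on $\mathbb C$. Hence $\psi=F\circ\phi$ lies in $X$. Let $w_i$ be complex numbers with sum $w=|w|e^{\mathrm i\vartheta}$, and let $Y=\sum_i|w_i|$. The Cauchy--Schwarz inequality gives $\sum_i\bigl|w_i-|w_i|e^{\mathrm i\vartheta}\bigr|\leq\sqrt{2Y(Y-|w|)}$, and consequently
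\[
\Bigl|\sum_iF(w_i)-F(w)\Bigr|\leq3q\sqrt{Y(Y-|w|)}.
\]
Apply this to the terms of the sum $\cL^m\phi(\omega)=\zeta^m\phi(\omega)$. Summing over $n$-step SAWs $\omega$ starting in $W$, and using Cauchy--Schwarz again, gives
\[
\sum_\omega z^n\bigl|\zeta^{-qm}\cL^m\psi(\omega)-\psi(\omega)\bigr|\leq3q\sqrt{u(u-u_n)}\qquad(m\geq0).
\]
If $\zeta^q\notin\Sigma$, the Ces\`aro means of $\zeta^{-qm}\cL^m\psi$ tend to zero by \eqref{spec}. As $|\psi|=|\phi|$, we would then have $u_n\leq3q\sqrt{u(u-u_n)}$ for every $n$. This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} C]
Choose $p\geq1$ such that $\zeta^p=1$ for all $\zeta\in\Sigma$. Applying \eqref{spec} to the function $1$ and evaluating at $x$ gives the stated expansion, with $A_j(x)=\sum_{\zeta\in\Sigma}\zeta^j(P_\zeta1)(x)$. These numbers are positive by Lemma \ref{order}.
\end{proof}

\section{Graphs with more than two ends}\label{sec:ends}

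It remains to prove Corollary \ref{ends}. The Cayley graphs in its statement are nonamenable by F\o lner's criterion. Quasi-transitive graphs with more than two ends are also known to be nonamenable, and we recall the standard counting argument.

\begin{proof}[Proof of Corollary \ref{ends}]
Let $U$ be a finite connected set whose removal leaves at least three infinite components. Choose $r$ so that every ball of radius $r$ contains an image of $U$. Given a finite nonempty set $A$, take a maximal family $U_1,\dots,U_j$ of disjoint images of $U$ inside $A$. Every vertex of $A$ is within distance $r$ of $\partial A$ or of some $U_i$. Hence $|A|\leq b_r(|\partial A|+j|U|)$.

Contract each $U_i$ to a point, and take a minimal tree containing $\partial A$ in the resulting graph. Each $U_i$ separates three vertices of $\partial A$ from one another, so it has degree at least three in this tree. All leaves of the tree lie in $\partial A$, and therefore $j\leq|\partial A|$. Thus $|A|\leq b_r(1+|U|)|\partial A|$, and Theorem \ref{main} applies.
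\end{proof}

\end{document}
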